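# Spaces of real maps to hypersurfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the real algebraic maps from a curve without real points to a smooth hypersurface of degree $d\ge 3$ in more than $2d^2+2d+6$ variables. We prove that they approximate the space of equivariant continuous maps, in homotopy, through a range which grows linearly with the degree of the maps.

---

A theorem of Segal [Se] says that the rational functions of large degree have the same homotopy groups as the continuous maps, in a range which increases with the degree. Cohen, Jones and Segal [CJS] asked which target varieties have this property. The known examples include flag manifolds [BHMM] and toric varieties [Gu]. There are homological results for quartic del Pezzo surfaces [DLTT], and Browning and Sawin [BS] studied affine hypersurfaces by a geometric form of the circle method.

Over the real numbers, one compares real morphisms with continuous maps that commute with complex conjugation. Segal treated real rational functions, and Mostovoy [Mo] real projective spaces. For more general rationally connected targets, the work we know of concerns existence and approximation of individual maps. Benoist and Wittenberg [BW] introduced the tight approximation property. For curves without real points, Wu [Wu] has proved existence of sections and weak approximation, and Beraldo [Be] has proved Lang's $C_r$ conjecture for nonreal function fields. These statements do not determine the topology of the space of maps of a given degree, or even its number of components. We determine it, in a stable range, in the following situation.

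**Setting 1.** Let $C$ be a smooth projective geometrically connected curve of genus $g$ over $\mathbf R$, with $C(\mathbf R)=\varnothing$.

**Setting 2.** Let $f\in\mathbf R[z_1,\dots,z_n]$ be a form of degree $d\ge3$ which defines a smooth hypersurface $X\subset\mathbf P^{n-1}$. We assume that
$$\delta=\frac{n-2d^2-2d-6}{2d+2}>0 .$$

The degree of a map $\varphi\colon C(\mathbf C)\to X(\mathbf C)$ is that of $\varphi^*\mathscr O(1)$. Let $\operatorname{Map}_e(C,X)$ be the space of continuous maps of degree $e$ which commute with conjugation. Let $\operatorname{Mor}_e(C,X)$ be the subspace of real morphisms. Both are empty when $e$ is odd.

**Theorem 1.** *There is a constant $c$, depending only on $C$, $n$ and $d$, such that for every even $e>0$ the inclusion*
$$\operatorname{Mor}_e(C,X)\longrightarrow \operatorname{Map}_e(C,X)$$
*induces bijections on homotopy and on integral homology in all degrees $i\le \delta e-c$.*

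Nothing is assumed about $X(\mathbf R)$; for instance, $f$ may be positive definite.

**Corollary 2.** *For every large even $e$, the space $\operatorname{Mor}_e(C,X)$ is non-empty and connected. Its fundamental group is $\mathbf Z^g\oplus\mathbf Z/2$, and its homotopy groups vanish in degrees $2,\dots,n-5$.*

Thus two real maps of the same large degree can always be joined through real algebraic maps.

The hypothesis $C(\mathbf R)=\varnothing$ cannot be dropped, however large $n$ is. Take $C=\mathbf P^1$, and let $X$ be a small smooth perturbation of the quartic $(z_1^2+z_2^2)^2=z_3^4+\dots+z_n^4$. Then $X(\mathbf R)\simeq (S^1\times S^{n-3})/\pm1$ has infinite first homology group. A loop in $X(\mathbf R)$ bounds a disc in $X(\mathbf C)$. The double of this disc is an equivariant map, whose degree can be changed by any even integer. Hence $\operatorname{Map}_e$ has infinitely many components for even $e$, while the semialgebraic set $\operatorname{Mor}_e$ has finitely many.

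The proof is a real form of the geometric circle method. An exponential sum with phase $F$ is replaced by the cohomology with compact supports of the set $\{F\ge0\}$, as in the Fourier–Sato transform [KS] and in Agrachev's duality for real quadrics [AL]. Following Pugin and Sawin [Sa], we estimate it in terms of the critical locus of $F$. Our bound for that locus is of the type obtained over finite fields by Hase-Liu [HL].

For a general real polynomial, a small critical locus gives no cancellation, as a definite quadratic form shows. Here, however, $-1$ is a sum of two squares in $\mathbf R(C)$. This forces about half of the eigenvalues of every relevant Hessian to be non-positive, and makes the Morse-theoretic arguments of Andreotti–Frankel [AF] and Hamm [Ha] available.

Section 1 contains two topological tools. Section 2 collects results on Hessians, on critical loci, and on the complement of $X$. In Section 3 we introduce the spaces of sections to be compared. Section 4 deduces the theorem from three propositions. The first, our estimate for "exponential sums", is proved in Section 5. The other two concern singularities of the space of solutions and are proved in Section 6.

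Coefficients are integral unless otherwise stated. We write $H_c$ for sheaf cohomology with compact supports. The notation $O(1)$ stands for a quantity bounded in terms of $C,n,d$. Since $c$ may be increased, we always assume that $e$ is large.

## 1. Two topological tools

### 1.1. Detecting an equation by half-spaces

**Proposition 1.1.1.** *Let $U$ be an oriented manifold of dimension $N$, let $W$ be a Euclidean space of dimension $w$, and let $\Phi\colon U\to W$ be a smooth map. Let $B$ be a closed subset of $Z=\Phi^{-1}(0)$ such that $\Phi$ is submersive along $Z\setminus B$. Let $s$ be an integer such that $\dim B\le N-s$ and*
$$H^i_c(\{\alpha\circ\Phi\ge0\})=0\qquad\text{for all } i>N-s\text{ and all }\alpha\in W^*\setminus\{0\}.$$
*Then $H_i(Z\setminus B)\to H_i(U\setminus B)$ is bijective for $i<s-w-1$.*

*Proof.* Put $U'=U\setminus B$ and $Z'=Z\setminus B$. Let $\mathbb D$ and $\mathbb S$ be the unit ball and sphere of $W^*\simeq W$, and let
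$$\Theta=\{(\alpha,x)\in\mathbb S\times U' : \alpha(\Phi(x))<0\}.$$
The projection $\Theta\to U'\setminus Z'$ is a bundle of open hemispheres. The Thom isomorphisms give
$$H_{i+w}(\mathbb D\times U',\Theta)\simeq H_i(Z'),\qquad H_{i+w}(\mathbb D\times U',\mathbb S\times U')\simeq H_i(U').$$
Up to sign, the two Thom classes are pulled back from $(W,W\setminus\{0\})$ by $\Phi(x)$ and by $-\alpha$. On $\Theta$, the segment joining these two vectors avoids $0$. The natural map between the left-hand groups is therefore, up to sign, the map induced by $Z'\subset U'$.

By the exact sequence of a triple, it suffices to show that $H_q(\mathbb S\times U',\Theta)=0$ for $q<s-1$. Let $A\subset \mathbb S\times U$ be defined by $\alpha(\Phi(x))\ge0$. By duality, this group is $H_c^{N+w-1-q}(A\setminus(\mathbb S\times B))$. The Leray spectral sequence over $\mathbb S$ shows that $H^i_c(A)=0$ for $i>N+w-1-s$. The same holds for $\mathbb S\times B$, by dimension. The assertion follows. ∎

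### 1.2. A local Lefschetz theorem

**Lemma 1.2.1.** *Let $\Psi\colon(\mathbf R^m,0)\to(\mathbf R^q,0)$ be a real analytic germ. Assume that for every $x$ near $0$ and every linear form $\alpha$ on $\mathbf R^q$, the quadratic form $\alpha\circ \mathrm d^2\Psi_x$ is non-positive on a $\nu$-dimensional subspace of $\ker \mathrm d\Psi_x$. Let $\mathbb S$ be a small sphere centred at $0$, and let $K=\mathbb S\cap\Psi^{-1}(0)$.*

*Then the pair $(\mathbb S,K)$ is $(\nu-1)$-connected, and $\mathbb S\setminus K$ has the homotopy type of a complex of dimension $\le m-1-\nu$.*

*Proof.* Put $\psi=|\Psi|^2$. Near $0$, the conditions $\psi(x)>0$ and $\nabla\psi(x)=\lambda x$ imply $\lambda>0$. Otherwise, the curve selection lemma would give an arc issuing from $0$ along which $\psi$ is positive and non-increasing.

Let $x\notin K$ be a critical point of $\psi|_{\mathbb S}$. Then $\ker \mathrm d\Psi_x$ is orthogonal to $\nabla\psi(x)$, hence tangent to $\mathbb S$. On this kernel, the Hessian of $\psi|_{\mathbb S}$ is
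$$y\longmapsto 2\langle\Psi(x),\mathrm d^2\Psi_x(y,y)\rangle-\lambda|y|^2 .$$
It thus has at least $\nu$ negative eigenvalues.

For small $\varepsilon>0$, there is no critical value in $(0,\varepsilon]$, and $\{\psi\le\varepsilon\}\cap\mathbb S$ deformation retracts onto $K$. A $C^2$-small perturbation makes $\psi$ a Morse function on $\{\psi\ge\varepsilon\}\cap\mathbb S$, with all indices $\ge\nu$. Morse theory for $\psi$ and for $-\psi$ gives the two assertions. ∎

Applied to a holomorphic $\Psi$, this gives Hamm's theorem [Ha]: in a complex local complete intersection, the link of a stratum of complex codimension $s$ is $(s-2)$-connected.

**1.2.2.** Let $Z$ be a Whitney stratified set, and let $B$ be a closed union of strata whose links are $(r-1)$-connected. Then $(O,O\setminus B)$ is $r$-connected for every open subset $O\subset Z$. Indeed, one removes the strata in order of increasing dimension, and each has a neighbourhood which is a bundle of cones over its link.

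## 2. Further preliminaries

### 2.1. Hessians on a curve without real points

By Witt's theorem [Wi], $-1$ is a sum of two squares in $\mathbf R(C)$. We can therefore fix a line bundle $M$ on $C$ and sections $a_0,a_1,a_2$ of $M$, with $a_0\ne0$, such that $a_0^2+a_1^2+a_2^2=0$.

**Lemma 2.1.1.** *Let $L$ be a line bundle on $C$, and let $\mathscr T\subset L^{\oplus n}$ be a coherent subsheaf. Let $x\in H^0(L)^n$ and $\alpha\in H^0(L^d)^*$. The quadratic form $y\mapsto\alpha(\mathrm d^2f_x(y,y))$ is non-positive on a subspace of $H^0(\mathscr T)$ of dimension at least $\frac12(h^0(\mathscr T)-n\deg M)$.*

*Proof.* Put $h=h^0(\mathscr T)$ and $h'=h^0(\mathscr T\otimes M^{-1})$, so that $h'\ge h-n\deg M$. Consider the injective linear map $H^0(\mathscr T\otimes M^{-1})^2\to H^0(\mathscr T)^4$ given by
$$(y,y')\longmapsto(y_1,\dots,y_4)=(a_0y,\ a_0y',\ a_1y+a_2y',\ a_2y-a_1y').$$
The cross terms cancel, and
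$$\sum_{l=1}^4 \mathrm d^2f_x(y_l,y_l)=(a_0^2+a_1^2+a_2^2)\big(\mathrm d^2f_x(y,y)+\mathrm d^2f_x(y',y')\big)=0 .$$
If our form is positive definite on a subspace $P$, then $P^4$ meets the image of this map only in $0$. Hence $4\dim P+2h'\le4h$, that is, $h-\dim P\ge h'/2$. ∎

We call a subspace of $H^0(L)^n$ *split* if it has the form $\bigoplus_i H^0(L(-D_i))$, for effective real divisors $D_i$.

**Lemma 2.1.2.** *For every subspace $T\subset H^0(L)^n$, there is a split subspace $N_0$ with $N_0\cap T=0$ and $\operatorname{codim}N_0\le\dim T+n$.*

*Proof.* Let $T_i\subset H^0(L)$ be the set of $i$th coordinates of those elements of $T$ whose first $i-1$ coordinates vanish. Then $\sum\dim T_i=\dim T$.

The ratio of two independent real sections is a non-constant meromorphic function, so it takes non-real values. Vanishing at a suitable closed point, which has degree $2$, thus imposes two conditions on any space of sections of dimension $\ge2$. By induction, there is a divisor $D_i$ of degree $\le\dim T_i+1$ such that $T_i\cap H^0(L(-D_i))=0$. The corresponding split subspace meets $T$ trivially, as one sees by looking at the first non-zero coordinate. ∎

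### 2.2. Linear forms and critical loci

In this subsection we work over $\mathbf C$. Let $A_1,A_2$ be line bundles, and let $\alpha$ be a linear form on $H^0(A_1\otimes A_2)$. Its *rank* is the rank of the pairing $(s_1,s_2)\mapsto\alpha(s_1s_2)$ on $H^0(A_1)\times H^0(A_2)$. We say that $\alpha$ is *supported* on an effective divisor $D$ if it kills the sections which vanish on $D$.

**Lemma 2.2.1.** *Assume that $\deg A_2-\deg A_1\ge2g-1$, and that $\alpha$ has rank $\rho<h^0(A_1)$. Then $\alpha$ is supported on a divisor of degree $\le\rho+g$. This divisor can be taken real if the data are real.*

*Proof.* Let $K_1\ne0$ be the left kernel of the pairing, and let $D$ be its base divisor. We have
$$\deg A_1+1-g-\rho\le\dim K_1\le\deg A_1-\deg D+1,$$
so that $\deg D\le\rho+g$. Two general elements of $K_1$ generate $A_1(-D)$. They give a surjection $A_2^{\oplus2}\to A_1\otimes A_2(-D)$, whose kernel $A_2\otimes A_1^{-1}(D)$ has no $H^1$. Hence $K_1\cdot H^0(A_2)=H^0(A_1\otimes A_2(-D))$, and $\alpha$ kills this space. ∎

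**Lemma 2.2.2.** *Let $A$ be a line bundle, and let $K\subset H^0(A^{d-1})$ be a subspace. The set of $x\in H^0(A)^n$ such that $\partial_if(x)\in K$ for all $i$ has dimension at most $n\lceil\dim K/(d-1)\rceil$.*

*Proof.* Put $m=\lceil\dim K/(d-1)\rceil$. Choose a point $t$ where the Wronskian of $K$ does not vanish. No non-zero element of $K$ vanishes at $t$ to order $\dim K$. If an element $x$ of our set vanishes to order $m$ at $t$, then all $\partial_if(x)$ are therefore zero. Since $X$ is smooth, $x=0$. Our set is thus a closed cone which meets a linear subspace of codimension $\le nm$ only at the origin. ∎

### 2.3. A spine for the complement of the hypersurface

Let $Y=\{z\in\mathbf C^n\setminus\{0\}:f(z)=0\}$. This space is $(n-3)$-connected [Mi]. Let $G$ be the group of transformations of $\mathbf C^n$ generated by $\mathbf C^*$ and conjugation.

**Proposition 2.3.1.** *There is a closed $G$-invariant set $\Sigma\subset\mathbf C^n$, containing $0$ and disjoint from $Y$, with the following properties.*

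1. *It is contained in a countable union of $C^1$ submanifolds of real dimension $\le n+1$.*
2. *For every $G$-bundle over a compact polyhedron, the inclusion $Y\subset\mathbf C^n\setminus\Sigma$ induces a weak equivalence between the spaces of sections of the associated bundles.*
3. *For $\lambda\in\mathbf C^*$ and $a\in\mathbf R$, the inclusion of $\{\operatorname{Re}(\lambda f)<a\}\setminus\Sigma$ in $\mathbf C^n\setminus\Sigma$ is a weak equivalence.*

*Proof.* On $\mathbf C^n\setminus\{0\}$, put $v=\overline{\nabla f}/|\nabla f|^2$. Then $\mathrm df(v)=1$, and $|v|$ is bounded by a constant times $|z|^{1-d}$. The vector field
$$\xi(z)=z-d\cdot f(z)v(z)$$
is the orthogonal projection of $z$ on $\ker \mathrm df_z$. Its flow is complete and $G$-equivariant. It preserves $f$ and does not decrease $|z|$.

Fix a small $\varepsilon>0$, and put $\Omega=\{|f(z)|<\varepsilon|z|^d\}$. On $\Omega$ we have $|\xi|^2\ge|z|^2/2$. Forward orbits which start in $\Omega$ thus stay there and tend to infinity exponentially. Let $\Sigma$ consist of $0$ and of the points whose orbit never enters $\Omega$.

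(1) Every non-zero point of $\Sigma$ is proportional to a point of $\Sigma\cap\{f=1\}$. On $\{f=1\}$, the field $\xi$ is the gradient of the analytic function $|z|^2/2$. The orbits in $\Sigma$ are bounded, so they converge to critical points by Łojasiewicz's theorem.

As $|z|^2$ is strictly plurisubharmonic, its Hessian at a critical point has at least $n-1$ positive eigenvalues. The centre-stable manifold theorem [Sh, Theorem III.7] gives a neighbourhood of each critical point, and a $C^1$ disc of dimension $\le n-1$ containing every point whose forward orbit stays in that neighbourhood. Countably many of these neighbourhoods cover the critical set. The images of their discs under the flow at negative integer times cover $\Sigma\cap\{f=1\}$. This proves (1).

(2) The flow carries every compact subset of $\mathbf C^n\setminus\Sigma$ into $\Omega$, and maps $\Omega$ into itself. So it suffices to retract $\Omega$ equivariantly onto $Y$. Starting from $z_0$, follow $\dot z=-f(z_0)v(z)$ for $0\le s\le1$. Then $f(z_s)=(1-s)f(z_0)$, while the logarithmic derivative of $|z_s|$ is bounded by a constant times $\varepsilon$. For small $\varepsilon$, the path remains in $\Omega$.

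(3) By homogeneity, we may take $\lambda=1$. Consider a map from a disc to $\mathbf C^n\setminus\Sigma$ whose boundary lies in $\{\operatorname{Re}f<a\}$. Use the flow of $\xi$ to make $|z|$ very large on the disc, without changing $f$. Then follow $-v$ until $\operatorname{Re}f<a$ on the whole disc. This takes a bounded time, so it takes place in $\Omega$. Throughout, the boundary stays in $\{\operatorname{Re}f<a\}$. Hence the relative homotopy groups vanish. ∎

## 3. Setup and notation

### 3.1. Spaces of sections

Let $S$ be the quotient of $C(\mathbf C)$ by conjugation. It is a closed non-orientable surface, whose points are the closed points of $C$.

Fix a real line bundle $L$ of degree $e$. The bundle $L^{\oplus n}$ descends to a bundle $E$ over $S$, with fibre $\mathbf C^n$ and structure group $G$. For a $G$-invariant set $A\subset\mathbf C^n$, let $\Gamma(A)$ be the space of continuous sections of $E$ with values in $A$. The space $\Gamma(Y)$ is $(n-5)$-connected. Put
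$$V=H^0(L)^n,\qquad W=H^0(L^d),\qquad \Phi\colon V\to W,\quad x\mapsto f(x).$$
These real vector spaces have dimensions $N=n(e+1-g)$ and $w=de+1-g$. We consider the following subsets of $V$:

- the cone $Z=\Phi^{-1}(0)$;
- the open set $U$ of sections which avoid $\Sigma$;
- the set $Z^\circ=Z\cap U$ of nowhere vanishing elements of $Z$;
- the set $B$ of points of $Z^\circ$ where $\mathrm d\Phi$ is not surjective.

We shall also let $L$ vary. Let $H\simeq\mathbf R^g$ be the space of anti-holomorphic $1$-forms on $C(\mathbf C)$ which are fixed by the real structure. For $\eta\in H$, the operator $\bar\partial+\eta$ defines a real line bundle $L_\eta$, with the same underlying smooth bundle as $L$. The spaces $V$ and $W$ attached to the $L_\eta$ form real analytic vector bundles $\mathscr V$ and $\mathscr W$ over $H$. The four sets above form subsets $\mathscr Z,\mathscr U,\mathscr Z^\circ,\mathscr B$ of $\mathscr V$. All our estimates will be uniform in the line bundle.

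### 3.2. Free sections

Put $\kappa=n/(d-1)-d$. One checks that
$$\kappa-d\ge2\delta,\qquad \delta+d=\frac{n-6}{2d+2}. \tag{3.2.1}$$

Let $x\in V_{\mathbf C}$ be non-zero, with base divisor $D$. View $x$ as a nowhere vanishing section of $L(-D)^{\oplus n}$. Let $T_x$ be the kernel of the surjection $\mathrm df_x\colon L(-D)^{\oplus n}\to L(-D)^d$. We say that $x$ is *$b$-free* if $H^1(T_x(-D'))=0$ for all effective divisors $D'$ of degree $\le b$.

**Lemma 3.2.2.** *For fixed $b\ge0$, the elements of $V_{\mathbf C}$ which are not $b$-free form a set of dimension $\le N-\kappa e+O(1)$. Here the constant also depends on $b$.*

*Proof.* Fix $D$ and $D'$. Put $A=L(-D)$, $a=\deg A$ and $A_1=A(-D')$. We claim that the corresponding $x$ with $H^1(T_x(-D'))\ne0$ form a set of dimension $\le(n-\kappa)a+O(1)$. We may assume that $a$ is large.

For such an $x$, there is a non-zero linear form $\alpha$ on $H^0(A_1\otimes A^{d-1})$ which kills $\sum_i\partial_if(x)H^0(A_1)$. Its rank exceeds $\deg A_1-3g$. Indeed, Lemma 2.2.1 would otherwise show that $\alpha$ is supported on a divisor $D''$ of degree $\le\deg A_1-2g$. The map $H^0(A_1)\to H^0(A_1|_{D''})$ is then surjective, and the $\partial_if(x)$ have no common zero. This forces $\alpha=0$.

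The right kernel of $\alpha$ thus has dimension $\le(d-2)a+O(1)$, and it contains the $\partial_if(x)$. By Lemma 2.2.2, each $\alpha$ accounts for a set of dimension $\le n(d-2)a/(d-1)+O(1)$. Since $\alpha$ depends on $da+O(1)$ parameters, the claim follows.

Finally, $D$ and $D'$ depend on $e-a+O(1)$ parameters, and $n-\kappa\ge1$. ∎

In particular,
$$\dim B\le N-\kappa e+O(1),\qquad \dim\mathscr B\le N-\kappa e+O(1). \tag{3.2.3}$$

For a fixed base divisor of degree $j$, the $0$-free elements of $Z_{\mathbf C}$ form a manifold of dimension $\chi(T_x)=N-w-(n-d)j$. Letting the divisor vary, and using Lemma 3.2.2 for the remaining elements, we obtain the following.

**Corollary 3.2.4.** *Fix $j\ge1$. For $e$ large, the scheme $Z_{\mathbf C}$ is a reduced complete intersection of dimension $N-w$. Its elements with at least $j$ base points, counted with multiplicity, form a closed subset of codimension $\ge(n-d-1)j$.*

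### 3.3. Sections which avoid the spine

We use Vassiliev's resolution of a discriminant [Va]; Aumonier [Au] applies it to holomorphic sections in a similar way. Since $\Sigma$ need not be semialgebraic, we first record a fact from dimension theory.

**3.3.1.** Let $\mathscr F$ be a sheaf on a locally compact separable metrizable space. If its stalks vanish outside a set of covering dimension $\le a$, then $H_c^i(\mathscr F)=0$ for $i>a$. Indeed, $\mathscr F$ is a filtered union of iterated extensions of quotients of sheaves $\mathbf Z_O$, with $O$ open. Each such quotient is extended by zero from a locally closed set of dimension $\le a$.

Let $p\colon P\to J$ be a smooth affine bundle of rank $b$ over a manifold. Suppose that $P$ parametrizes a smooth family of sections of $E$, affinely on each fibre. We call $P$ *$k$-ample* if there is an open set $S_0\subset S$ such that:

- no element of $P$ meets $\Sigma$ above $S\setminus S_0$;
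- each fibre of $p$ maps onto $\bigoplus_{t\in T}E_t$, for every $T\subset S_0$ with at most $k+1$ points.

Let $P^\circ\subset P$ be the open set of sections which avoid $\Sigma$.

For $1\le j\le k$, let $Q_j$ be the space of pairs $(\mu,\sigma)$, where $\mu$ is a probability measure on $S_0$ whose support $T$ has exactly $j$ points, and $\sigma\in\prod_{t\in T}\Sigma_t$. By Proposition 2.3.1 (1),
$$\dim Q_j\le(n+4)j-1 .$$
Let $P_j$ be the space of pairs $(x,\mu)$, with $x\in P$ and $\mu$ as above, such that $x(T)\subset\Sigma$. Let $\pi_j\colon P_j\to P$ be the projection. If $P$ is $k$-ample, then $P_j$ is an affine bundle over $J\times Q_j$.

**Lemma 3.3.2.** *Let $P$ be $k$-ample. There is a morphism of complexes $\mathbf Z_{P^\circ}\to\mathscr K$ on $P$ with the following properties.*

1. *The complex $\mathscr K$ is an iterated extension of $\mathbf Z_P$ and of the $R\pi_{j!}\mathbf Z[-1]$, for $1\le j\le k$.*
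2. *For every closed subset $A$ of a fibre of $p$, the map $H^i_c(A\cap P^\circ)\to H^i_c(A,\mathscr K)$ is bijective for $i\ge b-(n-6)k$.*

*Proof.* The probability measures on $S$ supported on at most $k$ points form a compact space of dimension $3k-1$. The pairs $(x,\mu)$ with $x(\operatorname{supp}\mu)\subset\Sigma$ form a closed subset of its product with $P$. This subset is filtered by the $P_j$, and its projection $\pi$ to $P$ is proper.

Define $\mathscr K$ by the triangle $\mathscr K\to\mathbf Z_P\to R\pi_*\mathbf Z$. Then (1) holds. As the image of $\pi$ avoids $P^\circ$, the map $\mathbf Z_{P^\circ}\to\mathbf Z_P$ lifts to $\mathscr K$. Let $\mathscr R$ be the cone of the lift.

The stalks of $\mathscr R$ lie in degrees $\le3k$. They vanish at any $x$ which meets $\Sigma$ in at most $k$ points, because $\pi^{-1}(x)$ is then empty or a simplex.

On a fibre of $p$, evaluation at $k+1$ variable distinct points of $S_0$ is a submersion. By Proposition 2.3.1 (1), the sections which meet $\Sigma$ in more than $k$ points lie in a countable union of $C^1$ images of manifolds of dimension $\le b-(n-3)(k+1)$. By 3.3.1, $H_c^i(A,\mathscr R)$ vanishes for $i>b-(n-3)(k+1)+3k$. This implies (2). ∎

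**Corollary 3.3.3.** *Let $P$ be $k$-ample.*

1. *The sheaves $R^ip_!\mathbf Z_{P^\circ}$ are locally constant for $i\ge b-(n-6)k$.*
2. *If $J$ is a vector space, the inclusion of $P^\circ\cap p^{-1}(0)$ in $P^\circ$ is bijective on $H_i$ for $i\le(n-6)k$.*

*Proof.* Over a ball in $J$, the affine bundle $P_j\to J\times Q_j$ is isomorphic to a pull-back from $Q_j$. Hence $Rp_!\mathscr K$ has locally constant cohomology sheaves, and (1) follows by base change.

For (2), put $\mathscr F=Rp_!\mathbf Z_{P^\circ}$. Under Poincaré duality, the inclusion corresponds to the product with the Thom class of the origin,
$$\mathscr F_0[-\dim J]\longrightarrow R\Gamma_c(J,\mathscr F).$$
This map is functorial in $\mathscr F$. By (1), it is an isomorphism for $\tau_{\ge b-(n-6)k}\mathscr F$. The other truncation contributes only in degrees $<\dim J+b-(n-6)k$. ∎

**Corollary 3.3.4.** *The maps $U\to\mathscr U\to\Gamma(\mathbf C^n\setminus\Sigma)$ are bijective on $H_i$ for $i\le(n-6)e/2-O(1)$.*

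*Proof.* By Riemann–Roch, $\mathscr V\to H$ is $k$-ample for $k=\lfloor(e-2g-1)/2\rfloor$. This settles the first map.

If $V'\supset V$ is a finite dimensional space of smooth sections of $E$, then $V'\to V'/V$ is also $k$-ample. Moreover, $\Gamma(\mathbf C^n\setminus\Sigma)$ is open in a Banach space in which the smooth sections are dense. Its homology is therefore the direct limit of the homology of its intersections with the spaces $V'$ [Pa]. This settles the composite map. ∎

## 4. Proof of the theorem

### 4.1. Three propositions

**Proposition 4.1.1.** *For every non-zero $\alpha\in W^*$, one has*
$$H^i_c(U\cap\{\alpha\circ\Phi\ge0\})=0\qquad\text{for } i>N-\frac{n-6}{2d+2}\,e+O(1).$$

**Proposition 4.1.2.** *There is a constant $c_1=O(1)$ with the following property. Let $B'$ be a closed semianalytic subset of $Z$ of dimension $\le N-w-s$. Then $(O,O\setminus B')$ is $\lfloor s/2-c_1\rfloor$-connected for every open set $O\subset Z$. The same holds with $\mathscr Z$ in place of $Z$.*

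**Proposition 4.1.3.** *The space $Z^\circ$ is non-empty and simply connected.*

These are proved in Sections 5 and 6. We first derive the main results from them.

### 4.2. Comparison of the spaces of sections

Let us call a map an *equivalence in the range* if it is bijective on $H_i$ for $i\le\delta e-O(1)$.

By Proposition 4.1.1, (3.2.1) and (3.2.3), we may apply Proposition 1.1.1 to $\Phi|_U$ with $s=(\delta+d)e-O(1)$. Since $w=de+O(1)$, the inclusion $Z^\circ\setminus B\to U\setminus B$ is an equivalence in the range. This holds for every $L_\eta$.

The manifolds $\mathscr Z^\circ\setminus\mathscr B$ and $\mathscr U\setminus\mathscr B$ are submersive over $H$. The Gysin morphism
$$\mathbf Z_{\mathscr Z^\circ\setminus\mathscr B}[-w]\longrightarrow\mathbf Z_{\mathscr U\setminus\mathscr B}$$
restricts on each fibre to the Gysin morphism of that fibre. On each fibre, its cone thus has no cohomology with compact supports in degrees $>N-\delta e+O(1)$. By the Leray spectral sequence over $H$, the same is true on the total space. By Poincaré duality, $\mathscr Z^\circ\setminus\mathscr B\to\mathscr U\setminus\mathscr B$ is an equivalence in the range.

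Now consider the commutative diagram
$$\begin{array}{ccccc}
\mathscr Z^\circ\setminus\mathscr B&\longrightarrow&\mathscr Z^\circ&\longrightarrow&\Gamma(Y)\\
\downarrow&&\downarrow&&\downarrow\\
\mathscr U\setminus\mathscr B&\longrightarrow&\mathscr U&\longrightarrow&\Gamma(\mathbf C^n\setminus\Sigma).
\end{array}$$
The lower arrows are equivalences in the range, by (3.2.3) and Corollary 3.3.4. The right vertical arrow is a weak equivalence, by Proposition 2.3.1 (2). The upper left arrow is $(\delta e-O(1))$-connected: apply Proposition 4.1.2 to the closure of $\mathscr B$, with $s=(\kappa-d)e-O(1)$. Therefore $\mathscr Z^\circ\to\Gamma(Y)$ is an equivalence in the range.

By Propositions 4.1.2 and 4.1.3, the fibres of $\mathscr Z^\circ\setminus\mathscr B\to H$ are non-empty and simply connected. A submersion is a Serre microfibration, and a microfibration with $r$-connected fibres is an $(r+1)$-connected map [GRW, Proposition 2.6]. Hence $\mathscr Z^\circ\setminus\mathscr B$ is simply connected, and so is $\mathscr Z^\circ$. As $\Gamma(Y)$ is simply connected, Whitehead's theorem shows that
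$$\mathscr Z^\circ\longrightarrow\Gamma(Y)\quad\text{is $(\delta e-O(1))$-connected.} \tag{4.2.1}$$

### 4.3. Conclusion: proof of Theorem 1 and Corollary 2

Let $\mathscr G$ be the group of equivariant continuous functions $C(\mathbf C)\to\mathbf C^*$, and let $\widetilde{\mathbf Z}$ be the orientation sheaf of $S$. The exponential sequence on $S$ shows that the components of $\mathscr G$ are contractible, and that
$$\pi_0(\mathscr G)=H^1(S,\widetilde{\mathbf Z})\simeq\mathbf Z^g\oplus\mathbf Z/2 .$$
It also shows that equivariant topological line bundles are classified by $H^2(S,\widetilde{\mathbf Z})=\mathbf Z$, that is, by their degree, which is even. Thus $\varphi^*\mathscr O(1)\simeq L$ for every $\varphi\in\operatorname{Map}_e(C,X)$, and $\Gamma(Y)\to\operatorname{Map}_e(C,X)$ is a principal $\mathscr G$-bundle.

By Hodge theory, an equivariant smooth $(0,1)$-form can be written uniquely as $\eta+\bar\partial v$. Here $\eta\in H$, and $v$ is an equivariant function with mean zero for a fixed invariant area form.

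Let $\mathscr G_0\subset\mathscr G$ be the subgroup of smooth functions $u$ such that $u^{-1}\bar\partial u\in H$. Every smooth element of $\mathscr G$ is uniquely a product $u\exp(v)$, with $u\in\mathscr G_0$ and $v$ as above. Hence $\mathscr G_0\to\mathscr G$ is a weak equivalence. The group $\mathscr G_0$ acts freely on $\mathscr Z^\circ$ by
$$u\cdot(\eta,x)=(\eta-u^{-1}\bar\partial u,\ ux).$$

For $\varphi\in\operatorname{Mor}_e(C,X)$, the same decomposition identifies $\varphi^*\mathscr O(1)$ with some $L_\eta$. This can be done continuously in $\varphi$, locally, and it is unique up to $\mathscr G_0$. So $\mathscr Z^\circ\to\operatorname{Mor}_e(C,X)$ is a principal $\mathscr G_0$-bundle.

Theorem 1 now follows from (4.2.1), by comparing the homotopy sequences of the two bundles. Corollary 2 follows because $\Gamma(Y)$ is $(n-5)$-connected. ∎

## 5. Cohomology of half-spaces

In this section we prove Proposition 4.1.1. Fix $\alpha\ne0$. Let $\rho$ be its rank with respect to the pair $(L,L^{d-1})$, and put $F=\alpha\circ\Phi$.

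### 5.1. Linear forms of small rank

Assume that $\rho\le de/(d+1)$. By Lemma 2.2.1, $\alpha$ is supported on a real divisor $D\neq0$ of degree $\le\rho+g$. We choose $D$ minimal.

Let $p\colon V\to H^0(L|_D)^n$ be the restriction map. It is surjective, and $F=F_D\circ p$ for a polynomial $F_D$. Let $J$ be the open set of jets whose values at the points of $D$ avoid $\Sigma$. It is a product of copies of $\mathbf C^n\setminus\Sigma$ and of a vector space, so it is simply connected. Put $A=J\cap\{F_D\ge0\}$.

We claim that $H^*_c(A,\Lambda)=0$ for every abelian group $\Lambda$. Choose a point of $D$, say of multiplicity $m$. In a local coordinate $t$, write the jet there as $\zeta_0+\dots+\zeta_{m-1}t^{m-1}$. Let us fix all coordinates of $J$ other than $\zeta_{m-1}$. By the minimality of $D$, there is a $\lambda\in\mathbf C^*$ such that, up to an additive constant,
$$F_D=\begin{cases}\operatorname{Re}\big(\lambda\, \mathrm df_{\zeta_0}(\zeta_{m-1})\big)&\text{if }m\ge2,\\ \operatorname{Re}\big(\lambda f(\zeta_0)\big)&\text{if }m=1.\end{cases}$$
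In the first case $\zeta_0\ne0$, so the corresponding slice of $A$ is a closed half-space. It has no cohomology with compact supports. In the second case the same vanishing follows from Proposition 2.3.1 (3), by duality. The Leray spectral sequence proves the claim.

The bundle $p^{-1}(J)\to J$ contains $U$. Taking $S_0=S\setminus\operatorname{supp}D$, it is $k$-ample for
$$k=\Big\lfloor \frac{e-\deg D-2g-1}{2}\Big\rfloor\ge \frac{e}{2d+2}-O(1).$$
By Corollary 3.3.3, the sheaves $R^qp_!\mathbf Z_U$ are constant on $J$ for $q\ge N-\dim J-(n-6)k$. By the claim, they have no cohomology with compact supports on $A$. The other values of $q$ contribute to $H_c^i(U\cap\{F\ge0\})$ only for $i<N-(n-6)k$. This proves Proposition 4.1.1 in this case.

### 5.2. An estimate on affine subspaces

The next lemma is a real counterpart of the theorem of Kato and Matsumoto [KM]. For an effective real divisor $T$, put $V_T=H^0(L(-T))^n$.

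**Lemma 5.2.1.** *Let $\gamma$ be the codimension of the complex critical locus of $F|_{V_T}$. For every $x_0\in V$, one has*
$$H_c^i\big((x_0+V_T)\cap\{F\ge0\}\big)=0\qquad\text{for } i>\dim V_T-\gamma/2+O(1).$$

*Proof.* It suffices to prove this vanishing with $x_0+V_T$ replaced by each of the two linear spaces $A=V_T$ and $A=V_T+\mathbf Rx_0$. Indeed, suppose that $x_0\notin V_T$. By homogeneity, the product of our set with $\mathbf R_{>0}$ is then open and closed in $((V_T+\mathbf Rx_0)\setminus V_T)\cap\{F\ge0\}$.

Let $\iota$ be the inclusion of $A\cap\{F>0\}$ in $A$. Let $\mathscr C$ be the cone of $\mathbf Z_{A\cap\{F\ge0\}}\to R\iota_*\mathbf Z$. The complex $R\iota_*\mathbf Z$ is conic, so its cohomology with compact supports equals its costalk at $0$ [KS, Proposition 3.7.5]. This costalk vanishes. Hence
$$H^i_c(A\cap\{F\ge0\})=H_c^{i-1}(A,\mathscr C).$$

The stalk of $\mathscr C$ at a zero $x$ of $F$ is the reduced cohomology of $\{F>0\}$ in a small ball around $x$. In particular, $\mathscr C$ is supported on the critical locus of $F|_A$. The complex critical locus of $F|_A$ is a cone, whose intersection with $V_{T,\mathbf C}$ is critical for $F|_{V_T}$. It therefore has dimension $\le\dim A-\gamma$.

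Choose a Whitney stratification of $A$ compatible with the sign of $F$ and with its critical locus. Let $x$ lie in a critical stratum of dimension $b$. By Lemma 2.1.2, applied to $L(-T)$, there is an affine normal slice at $x$ whose direction contains a split subspace of codimension $O(1)$. By Lemma 2.1.1, the restriction of $F$ to this slice satisfies the hypothesis of Lemma 1.2.1 with $\nu=(\dim A-b)/2-O(1)$.

By local triviality along the stratum, $\mathscr C_x$ therefore lies in degrees $\le(\dim A-b)/2+O(1)$. This stratum contributes to $H_c^*(A,\mathscr C)$ only in degrees at most
$$b+\frac{\dim A-b}{2}+O(1)\le\dim A-\frac{\gamma}{2}+O(1).\qquad∎$$

### 5.3. Linear forms of large rank

Assume that $\rho>de/(d+1)$. Apply Lemma 3.3.2 to $P=V$, over a point, with $k=\lfloor(e-2g-1)/2\rfloor$ and $A=\{F\ge0\}$. It suffices to bound the degrees in which each piece of $\mathscr K$ contributes to $H_c^*(A,\mathscr K)$. We count $\mathbf Z_V$ as the piece $j=0$.

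Let $T\subset S$ have $j\le k$ points. It is a divisor of degree $2j$, and $\dim V_T=N-2nj$. Let $\rho_T$ be the rank of the restriction of the pairing to $H^0(L(-T))\times H^0(L(-T)^{d-1})$. These two subspaces have codimensions at most $2j$ and $2(d-1)j$, so that
$$\rho_T\ge\rho-2dj .$$

An element $x\in V_{T,\mathbf C}$ is critical for $F|_{V_T}$ if and only if all $\partial_if(x)$ lie in the right kernel of this restricted pairing. That kernel has dimension $(d-1)(e-2j)+1-g-\rho_T$. By Lemma 2.2.2,
$$\gamma\ge \frac{n\rho_T}{d-1}-O(1).$$

For $j\geq1$, the fibres of $P_j\to Q_j$ are translates of the spaces $V_T$, and $\dim Q_j\le(n+4)j-1$. By Lemma 5.2.1 and the Leray spectral sequence, the $j$th piece contributes only in degrees at most
$$\begin{aligned}
(n+4)j+N-2nj-\frac{n\rho_T}{2d-2}+O(1)
&\le N-\frac{n-4}{2d}\,(2dj+\rho_T)+O(1)\\
&\le N-\frac{n-4}{2d+2}\,e+O(1).
\end{aligned}$$
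The same bound holds for $j=0$, directly from Lemma 5.2.1. This completes the proof of Proposition 4.1.1. ∎

## 6. Local structure of the space of solutions

### 6.1. Links: proof of Proposition 4.1.2

We treat $\mathscr Z$; the proof for $Z$ is the same, without the parameter. Choose a Whitney stratification of $\mathscr V$ compatible with $\mathscr Z$ and $B'$. Let $(\eta,x)$ be a point of a stratum contained in $B'$.

By Lemma 2.1.2, there is a split subspace $N_0=\bigoplus H^0(L_\eta(-D_i))$, of dimension $\ge w+s-n$, which meets the tangent space of the stratum trivially. Whenever $\deg L_\eta(-D_i)\le2g-2$, we enlarge $D_i$ until this degree is negative. This lowers $\dim N_0$ by $O(1)$. The spaces $\bigoplus H^0(L_{\eta'}(-D_i))$ now form an analytic subbundle of $\mathscr V$.

Trivialize $\mathscr V$ and $\mathscr W$ near $\eta$, in such a way that this subbundle becomes constant. In these coordinates, choose an affine normal slice to the stratum whose direction contains $N_0$. Let $\Psi$ be the restriction of $\Phi$ to the slice.

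At a point $(\eta',x')$ of the slice, we have $N_0\cap\ker \mathrm d\Psi=H^0(\mathscr T)$, where
$$\mathscr T=\ker\Big(\mathrm df_{x'}\colon\bigoplus_i L_{\eta'}(-D_i)\to L_{\eta'}^d\Big).$$
This space has dimension $\ge\dim N_0-w\ge s-O(1)$. On it, the second derivative of $\Psi$ is $\mathrm d^2f_{x'}$. By Lemma 2.1.1, we may apply Lemma 1.2.1 with $\nu=s/2-O(1)$. The link of the stratum in $\mathscr Z$ is thus $(s/2-O(1))$-connected, and we conclude by 1.2.2. ∎

### 6.2. Base points: proof of Proposition 4.1.3

The cone $Z$ is contractible. We must show that removing $\Delta=Z\setminus Z^\circ$ leaves it simply connected.

Choose $j_0=O(1)$ such that $(n-d-1)j_0/2-c_1\ge2$, and put $b=2(d-1)j_0$. Let $B'\subset Z$ be the Zariski closure of the set of elements which are zero, or have at least $j_0$ base points, or are not $b$-free. By Lemma 3.2.2, Corollary 3.2.4 and Proposition 4.1.2, the pairs $(Z,Z\setminus B')$ and $(Z^\circ,Z^\circ\setminus B')$ are $2$-connected.

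It remains to show that $(Z\setminus B',Z^\circ\setminus B')$ is $2$-connected. Connectivity can be checked on an open covering which is stable under finite intersections [tD, §6.7]. It therefore suffices to prove the following lemma.

**Lemma 6.2.1.** *Every $x_0\in\Delta\setminus B'$ has a neighbourhood in $Z$ such that $(O,O\setminus\Delta)$ is $2$-connected for every open subset $O$ of it.*

*Proof.* We show that $Z$ is locally the product of a complex analytic space and a Euclidean space. For this we use Drinfeld's finite dimensional model [Dr] for the neighbourhood of an arc.

Let $D$ be the base divisor of $x_0$. After a real linear change of coordinates, the divisor of $\partial_1f(x_0)$ equals $Q_0=(d-1)D$ near $D$. Let $R$ be the real scheme of triples $(Q,z_1,z')$, where $Q$ is an effective divisor of degree $\deg Q_0$,
$$z_1\in H^0(L|_Q),\qquad z'\in H^0(L|_{2Q})^{n-1},$$
and $z=(z_1,z')$ satisfies
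$$\partial_1f(z)=0\ \text{ on }Q,\qquad f(z)=0\ \text{ on }2Q .$$
Given the first equation, the second does not depend on the lift of $z_1$ to $2Q$.

For $x$ near $x_0$, take for $Q$ the part of the divisor of $\partial_1f(x)$ which lies near $D$, and restrict $x$. This defines an analytic germ $\theta\colon(Z_{\mathbf C},x_0)\to R_{\mathbf C}$, compatible with conjugation.

*The germ $\theta$ is smooth.* Consider a small extension $A'\to A$ of local Artin $\mathbf C$-algebras, with kernel $I$. Let $x$ be a deformation of $x_0$ over $A$, and let $(Q,z)$ be a lift of $\theta(x)$ to $A'$. We look for a compatible lift of $x$.

Away from $D$, lifts exist locally on the curve, because $Y$ is smooth. Near $D$, let $q$ be an equation of $Q$, and let $\tilde x$ be a local section which lifts $x$ and is compatible with $z$. Then $\partial_1f(\tilde x)$ is $q$ times a unit, and $f(\tilde x)\in Iq^2\mathscr O$. Subtracting $f(\tilde x)/\partial_1f(\tilde x)$ from $\tilde x_1$ gives a solution of $f=0$ which is still compatible with $(Q,z)$.

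The local lifts form a torsor under $I\otimes T_{x_0}(D-2Q_0)$. This sheaf has no $H^1$, since $x_0$ is $b$-free. Hence a global lift exists.

*The complex structure.* By smoothness, $Z$ is locally the product of $R(\mathbf R)$ and a Euclidean space. As $C$ has no real points, we can write $D=D_++\overline{D_+}$ with disjoint supports. Accordingly, the germ of $R_{\mathbf C}$ is a product $R_+\times\overline{R_+}$, and conjugation exchanges the factors. The germ of $R(\mathbf R)$ is therefore the complex analytic germ $R_+$.

A base point of a section near $x_0$ lies on $Q$. Thus $\Delta$ is the inverse image of the analytic subset $\Delta_+\subset R_+$ on which $z$ vanishes at some point of $Q$. By Corollary 3.2.4 and the smoothness of $\theta$, the space $R_+$ is a local complete intersection, and $\Delta_+$ has codimension $\ge n-d-1\ge3$.

By Hamm's theorem, the strata contained in $\Delta_+$ have simply connected links in $R_+$. The lemma follows from 1.2.2. ∎

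This proves Proposition 4.1.3, and the proof of Theorem 1 is complete.
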